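\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\def\IC{\mathbb C}\def\IP{\mathbb P}\def\IZ{\mathbb Z}\def\IE{\mathbb E}
\def\cO{\mathcal O}\def\cF{\mathcal F}\def\Mb{\overline{\mathcal M}}
\def\fM{\mathfrak M}\def\fZ{\mathfrak Z}\def\fB{\mathfrak B}\def\ngv{\mathfrak n}
\def\vir{{\rm vir}}\def\ch{{\rm ch}}\def\td{{\rm td}}\def\ev{{\rm ev}}
\def\head#1{\medskip\noindent{\it #1}\par\nopagebreak\noindent\ignorespaces}
\def\stmt#1{\medskip\noindent{\bf #1}\ }

\title{An All Genus Quantum K-Theory/Gopakumar--Vafa Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jockers and Mayr observed that the genus zero permutation equivariant quantum K-theory invariants of several Calabi--Yau 3-folds are universal combinations of Gopakumar--Vafa invariants. For ordinary quantum K-theory at genus zero this is now a theorem of Chou and Lee. We prove such a relation at every genus and for all Calabi--Yau 3-folds, allowing descendants, permutation symmetry and Chern--Simons levels. Its coefficients are integers, and it can be inverted over the integers. The Gopakumar--Vafa invariants of all genera are therefore integral combinations of holomorphic Euler characteristics. For the genus one invariants without insertions we find the multi-cover formula in closed form.
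\end{abstract}

\section{Introduction and summary}

The Gromov--Witten invariants of a Calabi--Yau 3-fold $X$ are fractional, because stable maps have automorphisms. Gopakumar and Vafa \cite{GV} traced them back to degeneracies $\ngv_{h,\gamma}$ of 5d BPS states through the expansion
\be\label{gv}
\sum_{g\ge0,\ \beta\ne0}N^{GW}_{g,\beta}\,\lambda^{2g-2}Q^\beta
=\sum_{h\ge0,\ \gamma\ne0,\ k\ge1}\frac{\ngv_{h,\gamma}}k\Big(2\sin\frac{k\lambda}2\Big)^{2h-2}Q^{k\gamma}\ ,
\ee
which we take as the definition of $\ngv_{h,\gamma}$. For the quintic at genus one it turns
$$
N^{GW}_{1,1}=\frac{2\,875}{12}\,,\qquad N^{GW}_{1,2}=\frac{407\,125}8\,,\qquad N^{GW}_{1,3}=\frac{243\,388\,750}3
$$
into the integers $0$, $0$ and $609\,250$ \cite{CdGP,BCOV}. Quantum K-theory \cite{GivW,Lee,Giv} extracts integers from the same moduli spaces in a different way. The simplest ones are
$$
N^{QK}_{g,\beta}=\chi\big(\Mb_{g,0}(X,\beta),\cO^\vir\big)\ .
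$$

In the 3d gauge theory/quantum K-theory correspondence of Jockers and Mayr \cite{JM}, the genus zero K-theoretic invariants count BPS states on a 3d world-volume. For eight Calabi--Yau 3-folds and at low degree, these authors found that the permutation equivariant invariants are universal linear expressions in the $\ngv_{0,\gamma}$. For ordinary quantum K-theory a formula for all degrees was then conjectured in refs.~\cite{JM2,GS} and proved by Chou and Lee \cite{CL1,CL2}. These results are confined to genus zero. In ref.~\cite{CL0} Chou and Lee propose that the equivalence should extend to higher genus and should yield an algebraic proof that the $\ngv_{g,\beta}$ are integers.

Here we prove this, in a form that includes the permutation equivariant theory. Every quantum K-theory invariant of genus $g$ and degree $\beta\ne0$ is a linear combination of the $\ngv_{h,\beta/k}$ with $h\le g$, with {\it integer} coefficients that do not depend on $X$. Conversely, $\ngv_{g,\beta}$ is a universal integral combination of the $N^{QK}_{h,\beta/k}$. At genus one the relation reads
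\be\label{g1}
N^{QK}_{1,\beta}=\sum_{k\gamma=\beta}\big(k\,\ngv_{1,\gamma}+b_k\,\ngv_{0,\gamma}\big)\ ,\qquad
b_k=k^2(\chi_{1-k}-2\chi_{2-k}+\chi_{3-k})+\chi_{2+k}-\chi_{2-k}\ .
\ee
Here $\chi_j=\chi(\Mb_{1,1},\IE^j)$, with $\IE$ the Hodge bundle. For $j\ge0$ this is the dimension of the space of modular forms of weight $j$. It vanishes for odd $j$, and for even $j\in\IZ$
\be\label{chij}
(\chi_0,\chi_2,\ldots,\chi_{10})=(1,0,1,1,1,1)\ ,\qquad \chi_{j+12}=\chi_j+1\ .
\ee
For the quintic one obtains
$$
N^{QK}_{1,1}=2\,875\,,\qquad N^{QK}_{1,2}=586\,250\,,\qquad N^{QK}_{1,3}=317\,841\,500\ .
$$

Our starting point is the Kawasaki formula, which was used to relate quantum K-theory to Gromov--Witten theory in refs.~\cite{GT,Giv} and applied to Calabi--Yau targets in refs.~\cite{CL1,CL2,Chou}. Instead of summing over orbifold strata, we push them forward to the moduli space of quotient curves. The idea of comparing virtual classes through a stack of covers is due to Costello \cite{Cos}, and has a K-theoretic version in ref.~\cite{CHL}. The integrality of the $\ngv_{g,\beta}$ for compact $X$ was first proved by Ionel and Parker \cite{IP} with symplectic methods. Their reduction to local curves, and that of Pardon \cite{Par}, are close in spirit to ours, but we use neither. A genus zero multi-cover formula for Morava K-theory has recently been derived from ref.~\cite{IP} by Yan \cite{Yan}.

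\bigskip\noindent{\bf Summary}\par\nopagebreak\noindent
In sect.~\ref{s:thm} we specify the targets and insertions and state the general multi-cover formula.

In sect.~\ref{s:univ} we prove the formula with complex coefficients. The main point is that the virtual class of a Calabi--Yau 3-fold is a zero-cycle, each point of which contributes as if it were a smooth curve.

In sect.~\ref{s:int} we show that the coefficients are integers, by evaluating the formula on a single toric 3-fold.

Sect.~\ref{s:comp} computes coefficients from the resolved conifold. We derive eq.~\eqref{g1}, as well as a formula for the genus zero permutation equivariant invariants without descendants.

Sect.~\ref{s:out} lists what remains open. The appendix contains the proofs of three lemmas.

\section{The multi-cover formula}\label{s:thm}

\subsection{Targets and insertions}

By a Calabi--Yau 3-fold we mean a smooth quasi-projective complex 3-fold $X$ such that $c_1(X)$ has degree zero on each compact curve, and such that $\Mb_{g,n}(X,\beta)$ is compact for all $0\ne\beta\in H_2(X,\IZ)$. This covers the projective case, the resolved conifold and the canonical bundles of del Pezzo surfaces. In components eq.~\eqref{gv} is
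\be\label{gvc}
N^{GW}_{g,\beta}=\sum_{k\gamma=\beta}\sum_{h=0}^g s_{g,h}\,k^{2g-3}\,\ngv_{h,\gamma}\ ,\qquad
\Big(2\sin\frac\lambda2\Big)^{2h-2}=\sum_{g\ge h}s_{g,h}\lambda^{2g-2}\ .
\ee
The first sum runs over pairs of an integer $k\ge1$ and an effective class $\gamma$. We do not assume that the $\ngv_{h,\gamma}$ of $X$ are integers.

Let $\fM_{g,n}$ be the stack of connected nodal curves $C$ of genus $g$ with an {\it unordered} set $\Sigma$ of $n$ distinct smooth points. No stability is imposed, and we write $\fM_g=\fM_{g,0}$. Fix ranks $\rho_1,\ldots,\rho_s\ge1$. An {\it insertion} is a perfect complex $\cF$ on the stack of pairs $(C,\Sigma)$ equipped with vector bundles of these ranks. Given algebraic vector bundles $V_a$ of rank $\rho_a$ on $X$, we pull $\cF$ back to
$$
M_\beta=[\Mb_{g,n}(X,\beta)/S_n]
$$
along $f\mapsto(C,\Sigma,f^*V_1,\ldots,f^*V_s)$ and define
\be
\langle\cF\rangle_{g,n,\beta}=\chi(M_\beta,\cO^\vir\otimes\cF)\in\IZ\ .
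\ee

This notation covers the usual correlators. Take a product $\bigotimes_i L_i^{m_i}\otimes\ev_i^*V_{a_i}$, with $L_i$ the cotangent lines, that is symmetric under a subgroup $G\subset S_n$. Tensor it with the dual of an irreducible representation $\nu$ of $G$, and push it forward along the finite \'etale map from the $G$-quotient to the $S_n$-quotient. The resulting insertion computes the multiplicity of $\nu$ in the permutation equivariant correlator of ref.~\cite{Giv}. Sums and differences of inputs are represented by complexes. One may also multiply by Hodge bundles, or by powers of $\det R\Gamma(C,f^*V_a)$, which implement the Chern--Simons levels of refs.~\cite{RZ,JM}.

\subsection{Statement and consequences}

For a curve class $\gamma$ put $d(\gamma)=(\int_\gamma c_1(V_1),\ldots,\int_\gamma c_1(V_s))\in\IZ^s$.

\stmt{Theorem.}{\it Fix $g$, $n$ and an insertion $\cF$.

\smallskip\noindent
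(a) There are functions $A_{h,k}:\IZ^s\to\IZ$, for $0\le h\le g$ and $k\ge1$, such that
\be\label{main}
\langle\cF\rangle_{g,n,\beta}=\sum_{k\gamma=\beta}\ \sum_{h=0}^gA_{h,k}\big(d(\gamma)\big)\ \ngv_{h,\gamma}
\ee
for every Calabi--Yau 3-fold $X$, all bundles $V_a$ of rank $\rho_a$ and all $\beta\ne0$.

\smallskip\noindent
(b) $A_{0,k}(d)$ is the degree $k$ invariant of the resolved conifold with $V_a=\cO(d_a)\oplus\cO^{\rho_a-1}$.

\smallskip\noindent
(c) There are integers $B^g_{h,k}$ such that, for every Calabi--Yau 3-fold and all $\beta\ne0$,}
\be\label{inv}
\ngv_{g,\beta}=\sum_{k\gamma=\beta}\ \sum_{h=0}^gB^g_{h,k}\ N^{QK}_{h,\gamma}\ .
\ee

At $g=0$, part (a) proves the universality observed in sect.~8.1 of ref.~\cite{JM}, for all 3-folds, degrees and Young tableaux. Part (b) confirms the suggestion of ref.~\cite{CL0} that the conifold supplies universal coefficients at higher genus. Part (c) implies $\ngv_{g,\beta}\in\IZ$. Finally, inserting eq.~\eqref{inv} into eq.~\eqref{main} reconstructs all correlators of non-zero degree from the numbers $N^{QK}_{h,\gamma}$, without introducing denominators.

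\section{Orbifold strata and universality}\label{s:univ}

\subsection{The Kawasaki formula}

For a stack $M$, let $I_rM$ be the stack of objects of $M$ together with an automorphism $\sigma$ of order exactly $r$. On $I_rM_\beta$ the virtual tangent space
\be\label{tvir}
T=T\fM_{g,n}+R\Gamma(C,f^*T_X)
\ee
splits into its $\sigma$-invariant part $T^{\rm fix}$ and the remainder $T^{\rm mov}$. The invariant part of the obstruction theory defines a virtual class on $I_rM_\beta$. The virtual Kawasaki formula \cite{Ton} states that
\be\label{kaw}
\langle\cF\rangle_{g,n,\beta}=\sum_{r\ge1}\int_{[I_rM_\beta]^\vir}\alpha\ ,\qquad
\alpha=\frac{\ch_\sigma(\cF)\ \td(T^{\rm fix})}{\ch_\sigma\Lambda_{-1}(T^{\rm mov})^*}\ ,
\ee
where $\ch_\sigma$ weights the Chern character of each eigenbundle by its eigenvalue.\footnote{The formula holds for compact Deligne--Mumford stacks with a perfect obstruction theory and an embedding into a smooth orbifold. For stable maps such an embedding is constructed in app.~A of ref.~\cite{GP}. The formula is applied to $M_\beta$ at arbitrary genus in part IX of ref.~\cite{Giv}.} Note that $\alpha$ depends on $X$ and $f$ only through the bundles $f^*T_X$ and $f^*V_a$ on $C$.

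\subsection{Quotient curves}

A stable map $f$ with automorphism $\sigma$ descends to the nodal curve $C/\sigma$. Forgetting the marked points and stabilizing, we obtain a factorization
\be\label{fact}
f:\ C\longrightarrow C/\sigma\longrightarrow D\xrightarrow{\ \bar f\ }X\ ,\qquad
\bar f\in \Mb_{h,0}(X,\gamma)\ ,\quad \gamma\ne0\ .
\ee
The first two arrows can be described without reference to $X$. Call a map $c:C'\to D$ of nodal curves a {\it contraction} if $Rc_*\cO_{C'}=\cO_D$. Let $\fZ_{h,r}$ be the stack of the following data:
\begin{itemize}
\item a curve $D\in\fM_h$ and a stable map $u:(C,\Sigma)\to D$, with $(C,\Sigma)\in\fM_{g,n}$;
\item an automorphism $\sigma$ of $(C,\Sigma)$ of order $r$, such that $u\sigma=u$ and $C/\sigma\to D$ is a contraction.
\end{itemize}
Since $H^1(\cO_D)=H^1(\cO_C)^\sigma$, this stack is empty unless $h\le g$. Let $p:\fZ_{h,r}\to\fM_h$ be the map that remembers $D$. In app.~\ref{a:Z} we prove

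\stmt{Lemma 1.}{\it The stack $\fZ_{h,r}$ is smooth, and $p$ is proper and of Deligne--Mumford type. The factorization \eqref{fact} gives an isomorphism
\be\label{fib}
\coprod_{\beta\ne0} I_rM_\beta\ \cong\ \coprod_{h,\ \gamma\ne0}\Mb_{h,0}(X,\gamma)\times_{\fM_h}\fZ_{h,r}\ ,
\ee
which identifies the virtual class on the left with the Gysin pullback $p^![\Mb_{h,0}(X,\gamma)]^\vir$.}
\medskip

Over the irreducible components $D_j$ of $D$ the map $u$ has degrees $\vec k=(k_j)$, with $1\le k_j\le r$. They need not be equal, since a power of $\sigma$ may act trivially on part of $C$. The class of $f$ is
\be\label{beta}
\beta=\sum_jk_j\,\bar f_*[D_j]\ .
\ee
The set of values $\{k_j\}$ is preserved under specialization. Hence the locus $\fZ^{(k)}_{h,r}$ where all $k_j$ equal $k$ is open and closed. On this locus $\beta=k\gamma$.

\subsection{Reduction to a smooth curve}

The virtual dimension of $\Mb_{h,0}(X,\gamma)$ is zero, so we can write
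\be\label{zero}
[\Mb_{h,0}(X,\gamma)]^\vir=\sum_i w_i\,[x_i]\ ,\qquad \sum_iw_i=N^{GW}_{h,\gamma}\ .
\ee
Here $w_i\in\mathbb Q$, and $[x_i]$ is the pushforward of the point class under a map $x_i:{\rm Spec}\,\IC\to\Mb_{h,0}(X,\gamma)$. As $p^!$ commutes with proper pushforward, eq.~\eqref{kaw} becomes a weighted sum of integrals of $\alpha$ over the classes $p^![x_i]$, which are supported on fibers of $p$. The curves $x_i$ may be singular, reducible or multiply covered. We now show that the integrals do not see this.

Let $\fB$ be the stack of curves $D\in\fM_h$ with vector bundles $U_0,U_1,\ldots,U_s$ of ranks $(3,\rho_1,\ldots,\rho_s)$ and total degrees $(0,d_1,\ldots,d_s)$. Bundles on a curve are unobstructed, so $\fB\to\fM_h$ is smooth. Therefore $\fB$ is smooth, and the locus where $D$ is smooth is dense in it. This locus is connected, because bundles of given rank and degree on a smooth curve form a connected stack. Hence $\fB$ is connected.

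A stable map $x_i=(D,\bar f)$ defines the point $(D,\bar f^*T_X,\bar f^*V_a)$ of $\fB$ with $d=d(\gamma)$. Replacing $f^*T_X$ by $u^*U_0$ and $f^*V_a$ by $u^*U_a$ extends $\alpha$ to $\fB\times_{\fM_h}\fZ_{h,r}$. For $b\in\fB$, let $I(b;\vec k)$ be the integral of $\alpha$ over the part of $p^![b]$ with degrees $\vec k$.

Choose a smooth chart $B\to\fB$ through $b$. By Lemma 1, $\fZ_B=B\times_{\fM_h}\fZ_{h,r}$ is a complex orbifold that maps properly to the manifold $B$. Let $Z\subset\fZ_B$ be open and closed. The Gysin image of $\alpha|_Z$ has a component in $H^0(B,\IC)$, whose value at $b'\in B$ is the integral of $\alpha|_Z$ over $p^![b']$. This integral is therefore locally constant in $b'$. We apply this in two cases.

\head{Unequal degrees}
Suppose that the $k_j$ are not all equal. By properness we can shrink $B$ to a connected analytic neighborhood of $b$, over which the part of the fiber with degrees $\vec k$ extends to an open and closed $Z\subset\fZ_B$. We may remove the open and closed loci $\fZ^{(k)}_{h,r}$ from $Z$. A smooth curve has only one component, so $Z$ now has empty fibers over the smooth curves. These are dense in $B$, and we conclude that $I(b;\vec k)=0$.

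\head{Equal degrees}
If $k_j=k$ for all $j$, we take for $Z$ the pullback of $\fZ_{h,r}^{(k)}$. Then $I(b;\vec k)$ is locally constant on $\fB$, and hence constant. Let $c_{h,k}(d)\in\IC$ be the sum of these constants over $r$. It can be computed on any one smooth curve $D$. The sum is finite, because the stable maps of degree $k$ to $D$ with given $(g,n)$ have automorphisms of bounded order.

\medskip
Combining the two cases with eqs.~\eqref{beta} and \eqref{zero}, we obtain
\be\label{gwform}
\langle\cF\rangle_{g,n,\beta}=\sum_{k\gamma=\beta}\sum_{h=0}^gc_{h,k}\big(d(\gamma)\big)\,N^{GW}_{h,\gamma}\ .
\ee
Inserting eq.~\eqref{gvc} gives eq.~\eqref{main}, with the complex coefficients
\be\label{Ac}
A_{h,k}(d)=\sum_{j|k}\ \sum_{h'=h}^g s_{h',h}\ j^{2h'-3}\ c_{h',k/j}(jd)\ .
\ee
Part (b) of the theorem follows, since the only non-zero Gopakumar--Vafa invariant of the conifold is $\ngv_{0,1}=1$ \cite{FP}.

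\subsection{Leading coefficients}\label{ss:lead}

Let $n=0$ and $\cF=\cO$, and denote the coefficients by $c^g_{h,k}$ and $A^g_{h,k}$. We compute them for $h$ close to $g$, using a smooth curve $D$.

For $h=g$ and $k=1$, stability forces $u$ to be an isomorphism. Thus $c^g_{g,1}=1$ and
\be\label{uni}
A^g_{g,1}=1\qquad\text{for all }g\ .
\ee
For $h=g\ge2$ there are no maps of degree $k>1$. For $h=g=1$ the map $u$ is an unramified cyclic cover, and $\sigma$ generates the deck group. At an unramified cyclic cover $p$ is \'etale. Moreover each eigenspace of $T$ has rank $(3h-3)+3(1-h)=0$, so that $\alpha=1$. It follows that $c^1_{1,k}=J_2(k)/k$, where $J_2(k)$ is the number of surjections $\IZ^2\to\IZ_k$. Using $\sum_{j|k}J_2(j)=k^2$ we find
\be\label{diag}
A^1_{1,k}=k\ ,\qquad\qquad A^g_{g,k}=k^{2g-3}\quad(g\ge2)\ .
\ee

For $h=g-1$ and $k=1$, the curve $C$ is $D$ with a contracted genus one tail, on which $\sigma$ acts non-trivially. The map $p$ is smooth there, with fiber $D$ times the twisted sectors of $\Mb_{1,1}$. Choose $U_0=T_D\oplus N$. Up to a trivial summand of rank zero, $T=T_D+T\Mb_{1,1}-\IE^*\otimes N$. Subtracting the untwisted sector from the Kawasaki formula for $D\times\Mb_{1,1}$ gives
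$$
c^g_{g-1,1}=\chi\big(\Lambda_{-1}(\IE\otimes N^*)\big)-\int c_2(\IE^*\otimes N)=(2-g)-\frac{2-g}{12}\ .
$$
For $g\ge3$, the only maps with $h=g-1$ and $k>1$ are the 15 unramified double covers of a genus two curve, which give $c^3_{2,2}=15/2$. With $s_{g,g-1}=(2-g)/12$ we obtain
\be
A^g_{g-1,k}=\frac{2-g}{12}\,k^{2g-5}(k^2+11)+
\begin{cases}15k/4&g=3,\ k\text{ even}\ ,\\ 0&\text{otherwise}\ ,\end{cases}\qquad (g\ge3)\ .
\ee
For example $A^3_{2,2}=-\frac52+\frac{15}2=5$. The next section shows that the denominators always cancel.

\section{Integrality}\label{s:int}

\subsection{A toric test geometry}

Since the coefficients \eqref{Ac} are universal, we may study them on a target of our choice. Let $S$ be the blow-up of $\IP^1\times\IP^1$ in two opposite torus fixed points, which is the toric del Pezzo surface of degree six. Let $Y$ be the total space of $K_S$. Peng \cite{Peng} and Konishi \cite{Kon} have shown, using the topological vertex \cite{LLLZ}, that the numbers $\ngv_{h,\gamma}(Y)$ are integers and that they vanish for fixed $\gamma$ and large $h$.

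Denote the two rulings of $S$ by $F_1,F_2$ and the exceptional curves by $e_1,e_2$. For $h\ge0$ set
\be\label{cls}
\gamma_h=2F_1+(h+1)F_2-e_1\ ,\qquad \gamma'_h=\gamma_h-e_2\ .
\ee
Both classes have intersection number one with $e_1$, so they are primitive. In app.~\ref{a:top} we prove

\stmt{Lemma 2.}{\it The invariants of $Y$ in the classes $\gamma_h$ and $\gamma_h'$ vanish at genus larger than $h$. At genus $h$ they are}
$$
\ngv_{h,\gamma_h}=(-1)^h(3h+5)\ ,\qquad \ngv_{h,\gamma_h'}=(-1)^{h+1}(3h+4)\ .
$$

\subsection{Integrality of the coefficients and inversion}

We prove $A_{h,k}(d)\in\IZ$ for all $d$, by induction on $k$ and, at fixed $k$, on $h$. Let $\gamma$ be $\gamma_h$ or $\gamma_h'$. Let $V_a$ be the pullback to $Y$ of $\cO(d_ae_1)\oplus\cO^{\rho_a-1}$, so that $d(\gamma)=d$. By Lemma 2, eq.~\eqref{main} for the class $k\gamma$ reads
\begin{align*}
\langle\cF\rangle_{g,n,k\gamma}=A_{h,k}(d)\,\ngv_{h,\gamma}&+\sum_{h'<h}A_{h',k}(d)\,\ngv_{h',\gamma}\\
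&+\sum_{j|k,\ j>1}\ \sum_{h'\le g}A_{h',k/j}(jd)\,\ngv_{h',j\gamma}\ .
\end{align*}
The left hand side is an Euler characteristic, and the sums on the right are integers by induction. Hence $(3h+5)A_{h,k}(d)$ and $(3h+4)A_{h,k}(d)$ are both integers, and so is their difference. This completes the proof of part (a).

For part (c), collect the coefficients for $n=0$, $\cF=\cO$ in the lower triangular integer matrices $\mathbf A_k=(A^g_{h,k})_{g,h}$. By eq.~\eqref{uni}, $\mathbf A_1$ has unit diagonal and thus an integral inverse. The integer matrices
\be
\mathbf B_1=\mathbf A_1^{-1}\ ,\qquad \mathbf B_k=-\mathbf A_1^{-1}\sum_{j|k,\ j>1}\mathbf A_j\mathbf B_{k/j}\quad(k>1)
\ee
form the inverse of $(\mathbf A_k)$ under Dirichlet convolution. Their entries are the coefficients in eq.~\eqref{inv}, and the theorem is proved.

\section{Computation of multi-cover coefficients}\label{s:comp}

\subsection{Localization on the conifold}

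By part (b) of the theorem, the coefficients of $\ngv_{0,\gamma}$ can be computed on the total space of $N_1\oplus N_2=\cO(-1)^{\oplus2}$ over $\IP^1$. We use virtual localization \cite{GP,Qu} with the weights of ref.~\cite{FP}. Thus $\IC^*$ acts on $(T\IP^1,N_1,N_2)$ with characters $(t,1,t^{-1})$ at $0$ and $(t^{-1},t,1)$ at $\infty$. The moduli spaces are compact, so the equivariant invariants are Laurent polynomials in $t$. Put
$$
\Delta=(1-t)(1-t^{-1})\ .
$$

A fixed locus is labeled by a bipartite graph. It is the quotient of a product of moduli spaces of curves by a finite group, generated by the graph automorphisms and the deck transformations of the edges. Its contribution is an average of traces over this group.

By the normalization sequence, $H^1(C,f^*N_1)$ contains the representation $\IC^{\rm edges}/\IC^{\text{vertices over }0}$ with trivial $\IC^*$-weight. The trace of a group element on $\Lambda_{-1}$ of this representation vanishes unless the element has equally many orbits on both sets. The bundle $N_2$ gives the same condition over $\infty$. As the graph is connected, a contributing element must permute all edges cyclically.

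There are then $m$ edges of a common degree $\ell$, with $m\ell=k$. If $a$ and $a'$ vertices lie over $0$ and $\infty$, then $a$ and $a'$ divide $m$, and they are coprime by connectedness. The graph has $m-a-a'+1\ge(a-1)(a'-1)$ loops. For $g\le1$ this leaves the stars with $m\ge1$ edges and, at $g=1$, two vertices joined by two edges.\footnote{At genus zero the same reduction to stars appears in ref.~\cite{Yan}.}

Consider a star with center over $0$. Let $z_e$ be the tangent line to the edge $C_e$ at the center, so that $z_e^\ell=t$. The weights of $H^1(C_e,f^*(N_1\oplus N_2))$ are $z_e^{j}$ with $0<|j|<\ell$. They cancel against those of $H^0(C_e,f^*T\IP^1)$, leaving $R\Gamma(C_e,f^*T_X)=1+t+t^{-1}$. For a stable central vertex one finds
\be\label{star}
T-T\Mb_{g,m}=(1-\IE^*)(1+t+t^{-1})+\sum_{e=1}^m\big(z_eL_e^*-1-z_e^{-1}\big)\ .
\ee
The terms $1-\sum_e1$ are minus the standard representation of $S_m$. An $m$-cycle has trace $m$ on $\Lambda_{-1}$ of this representation, which cancels the fraction $1/m$ of $m$-cycles in $S_m$. The star therefore contributes the trace of one $m$-cycle on
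\be\label{starc}
\frac1\Delta\ \chi\Big(\Mb_{g,m},\ \Lambda_{-1}\big(\IE\otimes(1+t+t^{-1})\big)\prod_e\frac{1-z_e}{1-L_e/z_e}\Big)\ ,
\ee
averaged over the deck transformations. For a center over $\infty$ one inverts $t$ and $z_e$.

\subsection{Permutation equivariant invariants at genus zero}

Let $\Phi\in K(X)$, and let $\pi$ be a map that forgets $n$ marked points. The sheaf $\cO^\vir$ pulls back under $\pi$ \cite{Lee}, and at any genus
\be\label{push}
R\pi_*\bigotimes_{i=1}^n\ev_i^*\Phi=W^{\otimes n}\ ,\qquad W=R\Gamma(C,f^*\Phi)\ .
\ee
Indeed, there is a natural $S_n$-equivariant map from right to left. Forgetting one point at a time shows that it is an isomorphism, since $W$ is unchanged by contractions. A permutation of cycle type $\mu=(\mu_i)$ thus has trace $\prod_i\Psi^{\mu_i}(W)$, in terms of the Adams operations.

On the conifold, a class of rank $\rho$ and degree $d$ is $\Phi=\rho+d\,(1-N_1)$, where $1-N_1=\cO_\infty$. The complex $R\Gamma(C,f^*\cO_\infty)$ equals $\sum_e(1+z_e+\cdots+z_e^{\ell-1})$ on a star with center over $0$. For a center over $\infty$ it equals $1-t+\sum_e(z_e+\cdots+z_e^\ell)$, with $z_e$ still the tangent line over $0$. Let $v$ be the eigenvalue on $\prod_ez_e$ of a group element that permutes the edges cyclically, so that $v^\ell=t^m$. In the two cases the traces of $\Psi^j$ are
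$$
\omega_j=\begin{cases}m\,\dfrac{1-t^j}{1-v^{j/m}}&m\,|\,j\ ,\\[1ex] 0&\text{otherwise}\ ,\end{cases}
\qquad\qquad \omega'_j=1-t^j+v^{j/m}\omega_j\ .
$$

At a fixed point of an $m$-cycle on $\Mb_{0,m}$, the special points on a marked component are one orbit of a rotation and at most one node. Such a component has no moduli, and $\prod_eL_e$ is equivariantly trivial there. By the Lefschetz formula and $\chi(\Mb_{0,m},\cO)=1$, the trace on eq.~\eqref{starc} is $\Delta^{-1}(1-v)/(1-v^{-1})=-v/\Delta$. For $m=2$ the result is the same, with the denominator coming from the smoothing of the node. The single edge contributes $(2-v-v^{-1})/\Delta$.

It follows that, on any Calabi--Yau 3-fold, the trace of a permutation of type $\mu$ on $\langle\Phi,\ldots,\Phi\rangle^{S_n}_{0,n,\beta}$ is $\sum_{k\gamma=\beta}a_k\,\ngv_{0,\gamma}$, with
\be\label{g0}
a_k=\lim_{t\to1}\frac1\Delta\sum_{m\ell=k}\frac1\ell\sum_{v^\ell=t^m}
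\Big[(2\delta_{m,1}-v)\prod_i(\rho+d\,\omega_{\mu_i})-v^{-1}\prod_i(\rho+d\,\omega'_{\mu_i})\Big]\ .
\ee
Here $\rho$ is the rank of $\Phi$ and $d=\int_\gamma c_1(\Phi)$.

\head{Comparison with known invariants}
For $n=0$ the sum in eq.~\eqref{g0} is $2-t^k-t^{-k}$. This gives $A^0_{0,k}=k^2$, in agreement with refs.~\cite{JM2,CL2}. For $\rho=0$, $d=1$ and $k=2$ one finds $a_2=1$ for $\mu=(1,1)$ and $a_2=5$ for $\mu=(2)$. The symmetric and antisymmetric representations therefore occur with multiplicities $3$ and $-2$. For $k=1$ and $d=2$ the multiplicities are $3$ and $1$. The degree two invariants of the quintic with two insertions of $1-\cO(-1)$ are then
$$
3\,\ngv_{0,2}+3\,\ngv_{0,1}=1\,836\,375\ ,\qquad \ngv_{0,2}-2\,\ngv_{0,1}=603\,500\ .
$$
These are the numbers obtained from the 3d partition function in ref.~\cite{JM}.

\subsection{Genus one}

The coefficient of $\ngv_{1,\gamma}$ in eq.~\eqref{g1} was found in eq.~\eqref{diag}. It remains to compute $b_k=A^1_{0,k}$, which is the value at $t=1$ of the equivariant conifold invariant $b_k(t)$.

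Let $\{G;\phi\}_m$ denote the trace of an $m$-cycle on $\chi(\Mb_{1,m},G(\IE)\prod_i\phi(L_i))$. It is additive in $\phi$, and a scalar factor $t$ in $\phi$ comes out as $t^m$. In app.~\ref{a:tr} we prove

\stmt{Lemma 3.}{\it For a Laurent polynomial $G$ one has $\{(1-\IE)G;1\}_m=\chi(\Mb_{1,1},(\IE^{1-m}-\IE)G)$. Moreover}
$$
\sum_{m|k}\{\IE(1-\IE);1-L\}_m=\chi_{2+k}+\chi_{2-k}\ .
$$

The genus one vertex of a star is its center. For $m=1$ it can be either end of the edge. The Hodge factor in eq.~\eqref{starc} is $H=(1-\IE)\big((1-\IE)^2+\Delta\,\IE\big)$, and the average over the deck group of an edge is
$$
\frac1\ell\sum_{z^\ell=t}\frac{1-z}{1-L/z}=\frac{1-L}{1-L^\ell/t}-t\,\delta_{\ell,1}\ .
$$
By Lemma 3 and $\chi_1=\chi_2=\chi_3=0$,
$$
\{H;1\}_k=\tau_k+\Delta\,\chi_{2-k}\ ,\qquad \tau_k=\chi_{1-k}-2\chi_{2-k}+\chi_{3-k}\ .
$$
The stars with center over $0$ therefore sum to $R(t)-t^k(\tau_k/\Delta+\chi_{2-k})$, where
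$$
R(t)=\sum_{m\ell=k}\Big\{\frac H\Delta\,;\,\frac{1-L}{1-L^\ell/t}\Big\}_m\ .
$$
As $t\to0$ or $t\to\infty$ one has $H/\Delta\to\IE(1-\IE)$. Hence $R(0)=0$, and $R(\infty)=\chi_{2+k}+\chi_{2-k}$ by Lemma 3.

The graph with a double edge occurs for $k=2\ell$. With $\epsilon$ the sign character of the exchange of the edges, its virtual tangent space is $(t+t^{-1})(1-\epsilon)-2\epsilon+z_1z_2+(z_1z_2)^{-1}$. It contributes
$$
P(t)=\frac{2(1+t)(1+t^{-1})}{\ell\,\Delta}\sum_{v^\ell=t^2}\frac1{(1-v)(1-v^{-1})}\ ,
$$
which vanishes at $t=0$ and $t=\infty$. Set $P=0$ for odd $k$. Adding all graphs gives
\be\label{rigid}
b_k(t)-\frac{2-t^k-t^{-k}}\Delta\,(\tau_k+\Delta\,\chi_{2-k})=R(t)+R(t^{-1})+P(t)-\frac{2\tau_k}\Delta-2\chi_{2-k}\ .
\ee
We finish with a standard rigidity argument (see e.g.\ ref.~\cite{Ok}). The left hand side is a Laurent polynomial. The right hand side tends to $\chi_{2+k}-\chi_{2-k}$ both at $0$ and at $\infty$. Both sides are therefore equal to this constant, and setting $t=1$ proves eq.~\eqref{g1}. The first twelve coefficients are
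$$
b_k=1,\ -8,\ 9,\ 1,\ 0,\ 1,\ 0,\ 1,\ 0,\ 2,\ -121,\ 290\ .
$$

\head{Example: The quintic}
Table~\ref{tab} evaluates eq.~\eqref{g1} on the Gopakumar--Vafa invariants of refs.~\cite{CdGP,BCOV}.

\begin{table}[ht]
\centering
\begin{tabular}{|c|r|r|r|}
\hline
$d$&$\ngv_{0,d}$&$\ngv_{1,d}$&$N^{QK}_{1,d}$\\
\hline
1&2\,875&0&2\,875\\
2&609\,250&0&586\,250\\
3&317\,206\,375&609\,250&317\,841\,500\\
4&242\,467\,530\,000&3\,721\,431\,625&246\,184\,090\,500\\
5&229\,305\,888\,887\,625&12\,129\,909\,700\,200&241\,435\,798\,587\,825\\
\hline
\end{tabular}
\caption{Genus one quantum K-theory invariants of the quintic.}\label{tab}
\end{table}

\section{Outlook and open questions}\label{s:out}

For $g\ge2$ we have closed formulas only for the coefficients in sect.~\ref{ss:lead}. The induction in sect.~\ref{s:int} determines all others from the invariants of the toric 3-fold $Y$, and hence from K-theoretic Hodge integrals. In view of eq.~\eqref{g1}, one may expect Siegel modular forms to appear at genus two.

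Our results concern the quantum K-theory side of the correspondence of ref.~\cite{JM}. We have not identified a 3d partition function that computes the higher genus invariants. Eq.~\eqref{g1} provides a test for any proposal.

The Calabi--Yau 3-fold condition was used to write the virtual class as a zero-cycle in eq.~\eqref{zero}, while Lemma 1 holds for any target. For Calabi--Yau $n$-folds with $n>3$, the components of positive degree in the Gysin image of $\alpha$ will contribute at $h=0$. It would be interesting to see whether they lead to integral genus one invariants in higher dimensions.

\appendix
\section{Appendix}

\subsection{The stack of cyclic covers}\label{a:Z}

We prove Lemma 1. In characteristic zero, the quotient of a family of nodal curves by a finite group acting on the fibers is again a flat family of nodal curves. Its formation commutes with base change.

\head{Smoothness}
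The stack $I_r\fM_{g,n}$ is smooth, because its deformation theory is the $\sigma$-invariant part of the unobstructed deformation theory of $(C,\Sigma)$. An infinitesimal deformation of $(C,\Sigma,\sigma)$ induces a deformation $C'$ of $C/\sigma$. If $c:C/\sigma\to D$ is a contraction, then $R^1c_*\cO=0$ implies that $c_*\cO_{C'}$ is a flat deformation of $\cO_D$. For any flat deformation $D'$ to which $c$ extends, the map $\cO_{D'}\to c_*\cO_{C'}$ is an isomorphism by Nakayama's lemma. So the contraction extends uniquely. Since stability is an open condition, $\fZ_{h,r}\to I_r\fM_{g,n}$ is \'etale, and $\fZ_{h,r}$ is smooth.

\head{Properness}
Stable maps of bounded degree to the fibers of a family of nodal curves form a proper Deligne--Mumford stack over the base \cite{BM,AV}. Its relative inertia stack is finite over it, and the order of $\sigma$ is locally constant. In our case the degree over each component is at most $r$. It remains to show that the open condition of being a contraction is also closed.

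Let $c:C'\to D$ be a family over a discrete valuation ring whose generic fiber is a contraction. The special fiber $c_0$ has degree one over each component of $D_0$. Hence $\cO_D\to c_*\cO_{C'}$ is an isomorphism outside finitely many points of $D_0$. The surface $D$ is Cohen--Macaulay, and $c_*\cO_{C'}$ has no sections supported on $D_0$, so this map is an isomorphism everywhere. Thus $c_0$ has connected fibers. As nodal curves are seminormal, $c_{0*}\cO=\cO_{D_0}$. The curves $C_0'$ and $D_0$ have the same arithmetic genus, which forces the finite length sheaf $R^1c_{0*}\cO$ to vanish.

\head{The fiber product}
Stabilization of a non-constant map is a contraction. It is unique and compatible with base change \cite{BM}. If $f$ is stable then so is $u$, since every component contracted by $u$ is contracted by $f$. This defines the map from left to right in eq.~\eqref{fib}.

Its inverse is $(\bar f,u)\mapsto\bar fu$, and we have to check that this composite is stable. A component contracted by $u$ is stable by assumption. Any other component contracted by $\bar fu$ maps onto a component $D_j$ contracted by $\bar f$. Its normalization has at least the genus of the normalization of $D_j$. It also has at least as many special points, because the points over a node of $D$ are nodes of $C$. So it is stable as well.

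\head{Virtual classes}
The obstruction theories of stable maps are induced by quasi-smooth derived mapping stacks \cite{STV}, which we denote by $\mathbf M_\beta$ and $\mathbf M_{h,\gamma}$. The invariant part of the obstruction theory on $I_rM_\beta$ is induced by the corresponding part of ${\rm Map}(B\IZ_r,\mathbf M_\beta)$. This derived stack parametrizes $(C,\Sigma,\sigma)\in I_r\fM_{g,n}$ together with a map $[C/\IZ_r]\to X$.

Composition with $u$ defines a morphism from $\mathbf M_{h,\gamma}\times_{\fM_h}\fZ_{h,r}$ to the union of these derived stacks. It covers the \'etale map $\fZ_{h,r}\to I_r\fM_{g,n}$. On relative tangent complexes it is
$$
R\Gamma(D,\bar f^*T_X)\longrightarrow R\Gamma(C,f^*T_X)^\sigma\ ,
$$
which is an isomorphism by the projection formula and $(Ru_*\cO_C)^\sigma=\cO_D$. Hence eq.~\eqref{fib} lifts to an equivalence of derived stacks. The map $p$ is quasi-smooth, being a map between smooth stacks. Virtual pullbacks along quasi-smooth maps are compatible with composition and derived base change \cite{Man,Khan}. The virtual class of the fiber product is therefore $p^![\Mb_{h,0}(X,\gamma)]^\vir$.

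\subsection{Invariants of maximal genus}\label{a:top}

Lemma 2 is an instance of the formula of Katz, Klemm and Vafa \cite{KKV} for curves of maximal genus; see ref.~\cite{GZ} for related results. We derive it from stable pairs \cite{PT}.

Let $\gamma$ be one of the classes \eqref{cls}. It meets the six toric curves $e_i$ and $F_a-e_i$ non-negatively, so it is nef and $\cO(\gamma)$ has no higher cohomology. The pair $(\gamma^2,-K_S\cdot\gamma)$ is $(4h+3,2h+5)$ for $\gamma_h$ and $(4h+2,2h+4)$ for $\gamma_h'$. Hence the arithmetic genus is $h$, and $w=h^0(\cO(\gamma))$ is $3h+5$ and $3h+4$, respectively.

If $\gamma=A+A'$ with $A,A'$ effective and non-zero, then $A\cdot A'>0$. Otherwise nefness would give $A^2,A'^2\ge-A\cdot A'\ge0$. By the Hodge index theorem $A$ and $A'$ would then be positive multiples of $\gamma$, and $A\cdot A'>0$ after all. It follows that for a decomposition $\gamma=\sum_iD_i$ into non-zero effective divisors,
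\be\label{conn}
\sum_i\chi(\cO_{D_i})=1-h+\sum_{i<j}D_i\cdot D_j\ \ge\ 1-h\ ,
\ee
with equality only if there is a single summand.

Let $Z_{PT}=1+\sum P_{m,\beta}\,y^mQ^\beta$ be the stable pairs partition function of $Y$. For a toric Calabi--Yau 3-fold, the coefficients of $\log Z_{PT}$ are rational functions of $y$ that agree with those of eq.~\eqref{gv} under $y=-e^{i\lambda}$ \cite{MOOP,PP}. Since $\gamma$ is primitive,
\be\label{pt}
\log Z_{PT}\big|_{Q^\gamma}=\sum_{h'}\ngv_{h',\gamma}\ y^{1-h'}(1+y)^{2h'-2}\ ,
\ee
where the sum is finite. It suffices to show that the lowest term of the left hand side is $(-1)^{w-1}w\,y^{1-h}$.

Let $\cO_Y\to\mathcal G$ be a stable pair with support curve $\Gamma$. As a set, $\Gamma$ lies in $S$. Filter $\cO_\Gamma$ by the powers of the ideal of $S$. The graded pieces are $\cO_{\Gamma_j}\otimes K_S^{-j}$, with subschemes $S\supset\Gamma_0\supset\Gamma_1\supset\cdots$. If $D_j$ is the divisorial part of $\Gamma_j$, the ampleness of $-K_S$ gives
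$$
\chi(\mathcal G)\ \ge\ \chi(\cO_\Gamma)\ \ge\ \sum_j\chi(\cO_{D_j})\ .
$$
Apply this to each factor of a product $\prod_iP_{m_i,\beta_i}$ with $\sum_i\beta_i=\gamma$. By eq.~\eqref{conn}, a non-zero product has $\sum_im_i\ge1-h$. Equality requires a single factor, and $\mathcal G=\cO_D$ with $D\in|\gamma|$.

At such a pair the tangent space to the moduli space is $H^0(\cO_D(D))\oplus H^0(K_S|_D)$. The second summand vanishes, because $H^0(K_S)=0$ and $H^1(K_S-D)=H^1(\cO(D))^*=0$. The moduli space is therefore $|\gamma|=\IP^{w-1}$. Its invariant is the signed Euler number $P_{1-h,\gamma}=(-1)^{w-1}w$, as required.

\subsection{Traces on $\Mb_{1,m}$}\label{a:tr}

We prove Lemma 3. The class $1-\IE^{-1}$ is the direct image of $\cO$ under $\Mb_{1,m+1}\to\Mb_{1,m}$. Hence $\{(1-\IE)G;1\}_m$ is the trace of the $m$-cycle on $\chi(\Mb_{1,m+1},-\IE\,G)$. Now forget the $m$ permuted points. By eq.~\eqref{push} this produces the factor $\Psi^m(1-\IE^{-1})=1-\IE^{-m}$ on $\Mb_{1,1}$, which proves the first identity.

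Put $\theta_m=\{\IE(1-\IE);1-L\}_m$. We will show that
\be\label{theta}
\theta_2=2\ ,\qquad \theta_4=\theta_6=-1\ ,\qquad \theta_m=0\quad\text{otherwise}\ .
\ee
This implies the second identity. Indeed, by eq.~\eqref{chij} both of its sides then vanish for odd $k$, have period 12, and take the values $2,1,1,1,2,0$ at $k=2,4,\ldots,12$.\footnote{The second identity can also be deduced from the permutation equivariant string and dilaton equations of ref.~\cite{ACHL}.}

\head{The cases $m=1,2$}
We have $\theta_1=\chi_1-2\chi_2+\chi_3=0$. On $\Mb_{1,2}$ the transposition is realized by the involution $x\mapsto p_1+p_2-x$ of the universal curve, which acts on $\IE$ by $-1$. Thus $\theta_2=\chi(\Mb_{1,2},-(\IE+\IE^2)(1-L_1^2))$. Since $L_1=\IE(\delta)$, with $\delta$ the divisor $p_1=p_2$, the direct images of $1$ and $L_1^2$ on $\Mb_{1,1}$ are $1-\IE^{-1}$ and $1+\IE^2$. This gives $\theta_2=\chi_0+\chi_1+\chi_3+\chi_4=2$.

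\head{The case $m\ge3$}
We use the Lefschetz--Kawasaki formula on the stack of $(C,p_1,\ldots,p_m,\sigma)$ with $\sigma(p_i)=p_{i+1}$. Let $\eta$ be the eigenvalue of $\sigma$ on $\IE$, let $\xi$ be that of $\sigma^m$ on $L_1$, and let $\psi=c_1(L_1)$. The numerator of the integrand is
\be\label{num}
\eta e^{c_1(\IE)}\,\big(1-\eta e^{c_1(\IE)}\big)\,\big(1-\xi e^{m\psi}\big)\ .
\ee

Consider first a fixed component whose generic curve is singular. The marked points form one orbit, so they have the same distance from the minimal subcurve of genus one. By stability $p_1$ then lies either on the end of a rational tail, or on a cycle of rational curves without tails. A power of $\sigma$ can reflect such a cycle about the component of $p_1$ only if $m\le2$. So in both cases the marked points on this component form one orbit of a rotation that fixes the nodes. This configuration has no moduli, and $\sigma^m$ acts trivially on it. Thus $\xi=1$ and $\psi=0$, and eq.~\eqref{num} vanishes.

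Next let the generic curve be smooth. If $\sigma$ is a translation, the fixed component has dimension one and $\eta=\xi=1$. Then eq.~\eqref{num} vanishes to second order and does not contribute. Otherwise $\eta$ has order 3, 4 or 6. We will use
$$
\frac{\eta(1-\eta)}{1+\eta}+\frac{\bar\eta(1-\bar\eta)}{1+\bar\eta}=2-\eta-\bar\eta=3,\ 2,\ 1
$$
in these three cases. There are two types of orbits of size $m\ge3$.

For a free orbit, $m$ is the order of $\eta$. The fixed component is covered by the curve $C\ni p_1$. The degree of the covering is the order of the centralizer of $\sigma$ in ${\rm Aut}(C)$, which is $18,8,6$ for $m=3,4,6$. The degree of $\psi$ on $C$ is the number of points with non-trivial stabilizer, which is $3,4,6$. Hence $\int\psi=\frac16,\frac12,1$. As a representation of $\sigma$, the cotangent space $H^0(\omega_C^2(\sum_ip_i))$ is the regular representation plus $\eta^2-\eta$. The denominator of the Lefschetz formula is therefore $m(1+\eta)$, while eq.~\eqref{num} is $-m\eta(1-\eta)\psi$. Summing over $\eta$ gives the contributions $-\frac12,-1,-1$ for $m=3,4,6$.

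The only other orbit has $m=3$, with $\eta$ of order six and the $p_i$ at the non-zero 2-torsion points. For each $\eta$ this is an isolated fixed point with automorphism group of order two. One has $\xi=-1$, and the denominator is $(1-\eta^2)(1-\eta^3)/(1-\eta)=2(1+\eta)$. These points contribute $+\frac12$ to $\theta_3$, which completes the proof of eq.~\eqref{theta}.

\end{document}
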